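\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist{topsep=0.25em,itemsep=0.15em}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
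\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}

\title{Proper Agnostic Learning of Convex Sets under Gaussian Marginals\\
Takes Doubly Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Gaussian distribution on $\R^d$, polynomial regression agnostically learns
convex sets to any constant accuracy in time $2^{\widetilde O(\sqrt d)}$, and
intersections of $K$ halfspaces in time $d^{O(\log K)}$. Its hypotheses are not
convex. We ask what it costs to output a convex set.

We show that the cost is a full exponential. There is an absolute constant $\eps_0>0$
such that, under the randomized Exponential Time Hypothesis, proper agnostic learning
of convex sets to error $\OPT+\eps_0$ requires time $\exp\exp(d^{1/2-o(1)})$. We give
a matching algorithm with run-time $\exp\exp(\widetilde O(\sqrt d))$.

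For intersections of $K$ halfspaces we prove a lower bound of
$\exp\exp((\log K)^{1-o(1)})$, in dimension $\mathrm{polylog}(K)$ and even if the
learner may output an arbitrary convex set. Thus the term $2^{\widetilde O(K^2)}$ in
the recent proper learner of Tikhonov and Vasilyan cannot be made quasi-polynomial.
Both bounds come from a reduction from worst-case 3SAT in which the marginal is exactly
Gaussian and the accuracy is constant.
\end{abstract}

\section{Introduction}

This paper concerns \emph{proper agnostic learning} of convex sets and polytopes from
Gaussian data. We identify a set $C\subseteq\R^d$ with the classifier that equals $+1$
exactly on $C$.

\begin{definition}[Proper agnostic learning]
Let $\mathcal F$ be a class of subsets of $\R^d$. An \emph{agnostic learner} for
$\mathcal F$ with accuracy $\eps$ receives i.i.d.\ samples from a distribution $D$ on
$\R^d\times\{\pm1\}$ whose first marginal is the standard Gaussian. With probability
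at least $0.9$ it returns a hypothesis $h$ with
\[
\err_D(h):=\Pr_{(x,y)\sim D}[h(x)\ne y]\le \OPT_{\mathcal F}+\eps,
\qquad \OPT_{\mathcal F}:=\inf_{C\in\mathcal F}\err_D(C).
\]
The learner is \emph{proper} if $h\in\mathcal F$. Any representation of $h$ is allowed,
provided that $h$ can be evaluated within the learner's time bound.
\end{definition}

The standard agnostic learner is polynomial regression \cite{KKMS08,KOS08}, which is
improper. A growing line of work shows that under Gaussian marginals its run-time can
be nearly matched by proper learners. This is known for halfspaces \cite{DKKTZ21}, for
functions of a fixed number of halfspaces \cite{TV26}, and for Lipschitz functions
\cite{LMV26b}. It is natural to hope that the same holds for every basic geometric
class.

Polytopes are the first place where the known bounds diverge. At constant accuracy,
intersections of $K$ halfspaces can be learned improperly in time $d^{O(\log K)}$. The
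proper learner of Tikhonov and Vasilyan \cite{TV26} needs an additional
$2^{\widetilde O(K^2)}$ steps, which it spends on an exhaustive search in a
low-dimensional subspace. We prove that a cost of this kind is unavoidable. For the
class of all convex sets, we determine the run-time up to $o(1)$ in the top exponent.
Table~\ref{tab} gives a summary.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Concept class} & \textbf{Improper} & \textbf{Proper, upper bound} & \textbf{Proper, lower bound}\\
\midrule
Convex sets & $2^{\widetilde O(\sqrt d)}$ & $\exp\exp(\widetilde O(\sqrt d))$ & $\exp\exp(d^{1/2-o(1)})$\\
 & \cite{KOS08} & this work & this work\\
\midrule
Intersections of & $d^{O(\log K)}$ & $d^{O(\log K)}+\exp\exp(O(\log K))$ & $\exp\exp((\log K)^{1-o(1)})$\\
$K$ halfspaces & \cite{KOS08} & \cite{TV26} & this work\\
\bottomrule
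\end{tabular}
\caption{Run-time of agnostic learning under Gaussian marginals at a small constant
accuracy. The lower bounds assume the randomized Exponential Time Hypothesis.}
\label{tab}
\end{table}

\paragraph{Comparison with improper learning algorithms.}
For both classes, a predictor as accurate as the best convex set is far cheaper to find
than a convex set of that accuracy. The obstacle is computational. Our proper learner
for convex sets uses only $2^{\widetilde O(\sqrt d)}$ samples, and our lower bounds
hold even when the learner is given the entire distribution as a circuit of that size.

\paragraph{Comparison with earlier hardness results.}
The standard lower bounds under Gaussian marginals are for statistical query algorithms
\cite{DKPZ21,HSSV22} or rest on lattice assumptions \cite{DKR23}. They apply to
improper learners too, so they cannot exceed the cost of polynomial regression. Fitting
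a convex set to a finite weighted point set is NP-hard \cite{ALP22}. Such instances
rely on carefully placed points, whereas we may choose only the labels, and the hardness
has to show on a constant fraction of Gaussian space. We are not aware of earlier
published work that separates proper from improper agnostic learning for these classes
under Gaussian marginals.

\subsection{Our Contributions}

The main theorem is a gap reduction.

\begin{theorem}[Hardness of fitting a convex set]\label{thm:main}
There is an absolute constant $\eps_0>0$ with the following property. For every constant
$\xi>0$ there is a randomized algorithm that takes a 3CNF formula $\varphi$ of
sufficiently large size $n$ and runs in time $2^{(\log n)^{1+\xi}}$. It outputs integers
$d\le(\log n)^{2+\xi}$ and $K\le 2^{(\log n)^{1+\xi}}$, a number $\alpha$, and a
randomized circuit of size $2^{\widetilde O(\sqrt d)}$ that labels points of $\R^d$. Let
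$D$ be the law of a standard Gaussian point and its label. With probability at least
$0.9$:
\begin{enumerate}
\item if $\varphi$ is satisfiable, some intersection of $K$ halfspaces has error at most
$\alpha$ on $D$;
\item if $\varphi$ is unsatisfiable, every convex set has error at least
$\alpha+3\eps_0$ on $D$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Lower bounds for proper learning]\label{cor:main}
Assume that 3SAT has no randomized algorithm with run-time $2^{n^{o(1)}}$, which follows
from the randomized Exponential Time Hypothesis. Let $\xi>0$ be any constant.
\begin{enumerate}
\item No proper agnostic learner for convex sets with accuracy $\eps_0$ runs in time
$\exp\exp(d^{1/2-\xi})$.
\item No agnostic learner for intersections of $K$ halfspaces with accuracy $\eps_0$,
whose hypotheses are convex sets, runs in time
$\exp\exp\big(d^{1/2-\xi}+(\log K)^{1-\xi}\big)$.
\end{enumerate}
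\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with a sufficiently small constant in place of $\xi$. Run
the learner on $D$, estimate the error of its hypothesis on $O(1/\eps_0^2)$ new samples,
and accept if the estimate is below $\alpha+2\eps_0$. This decides 3SAT in time
$\exp\exp((\log n)^{1-\Omega(\xi)})=2^{n^{o(1)}}$.
\end{proof}

The first bound also holds for estimating the distance of a Boolean function from
convexity (Remark~\ref{rem:boolean}). Its exponent $1/2$ is optimal.

\begin{theorem}[Proper learning of convex sets]\label{thm:upper}
For $d\ge2$ and $\eps\in(0,1/2)$, convex sets have a proper agnostic learner with
accuracy $\eps$ that uses $d^{O(\sqrt d/\eps^4)}$ samples and runs in time
$\exp(d^{O(\sqrt d/\eps^4)})$.
\end{theorem}

We make no attempt to optimize $\eps_0$. The reduction takes quasi-polynomial time, so
it does not give NP-hardness in the strict sense, and it leaves open whether polytopes
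require time $2^{K^{\Omega(1)}}$. It says nothing about the realizable case.

\subsection{Proof overview}

\paragraph{Convexity acts as a Lipschitz constraint.}
Write a point as $(p,s,h)$, where $p$ is a location, $s\in\R^6$, and $h$ is a height.
Just below a suitable convex surface, we place positive labels near $s=\pm e_j$ and
negative labels near $s=0$. Over each location a good convex set must then choose one
of the two signs. Pr\'ekopa's theorem shows that these choices are close to an
$O(1)$-Lipschitz function of $p$. Conversely, sufficiently smooth choices are realized
by a polytope. So convex sets can express constraint satisfaction problems over
Lipschitz functions (Section~\ref{sec:convex}).

This gadget occupies Gaussian measure $e^{-\Theta(N)}$, where $N$ is roughly its
dimension. We fill space with randomly rotated copies of it. The copies are nearly
independent once $d\ge N^2$, which is where the exponent $1/2$ comes from.

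\paragraph{Obtaining a constant gap.}
One would like to represent each variable by a region on which the Lipschitz function
is constant, with long wires leading to the constraints. But a Lipschitz function can
change its value along a long wire at a vanishing cost. To prevent this, we take the
product of $R$ copies of the space. A Lipschitz function on the product has squared
gradient $O(1/R)$ in a typical factor, so for large $R$ it is nearly constant along the
wires of that factor. The intended solution is the product of the signs in all factors.
It stays smooth because the signs change only in narrow necks of mass $1/R$. For the
same reason, a random point lies in a neck in exactly one factor with constant
probability, and there we test a constraint (Section~\ref{sec:labeling}).

\paragraph{Keeping the dimension small.}
The number $R$ is polynomial in the length of the wires. To reach
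$N=(\log n)^{1+o(1)}$, we need $n$ variables joined by wires of length
$(\log n)^{o(1)}$. We draw the instance on a flat torus $\R^m/\Lambda$, where $\Lambda$
comes from the dual of a tensor Reed--Solomon code, and we build a PCP that is local on
this torus (Section~\ref{sec:pcp}). The torus need not embed in Euclidean space. We
represent each of its points by a well-connected Euclidean set instead.

\subsection{Related Work}

\paragraph{Proper learning.}
The closest work is \cite{TV26}, whose bound for intersections motivated this paper.
Proper agnostic learners are also known for monotone functions \cite{LV25} and for
convex functions \cite{PMMN25}. Lange, Marcussen and Vasilyan \cite{LMV26a} agnostically
learn convex sets in time $2^{\widetilde O(\sqrt d)}$ with a hypothesis that is
adversarially robust. By Corollary~\ref{cor:main}, robustness cannot be strengthened to
convexity there. The best dependence on $\eps$ for improper learning is due to
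\cite{PSW26}. In the distribution-free setting, proper and improper agnostic learning
are separated for halfspaces with a margin \cite{DKM19}.

\paragraph{Geometry.}
Filling Gaussian space with random distant caps follows Nazarov's construction of convex
sets with large surface area \cite{Naz03}. Flat tori built from codes were used by Khot
and Naor \cite{KN06} as spaces that embed poorly in Hilbert space, and their example
suggested our choice of geometry.

\paragraph{Structured PCPs.}
Routing a PCP onto a prescribed graph is a standard technique; see \cite{DM11,BMV24}.
Our amplification step adapts the plurality decoding of \cite{Din07} and the use of
sampling for fault tolerance in \cite{BMV24}. Cayley graphs on duals of polynomial codes
appear in \cite{BGHMRS15}.

\section{Notation}

We write $\gamma_k$ for the standard Gaussian measure on $\R^k$ and for its density, and
$|\cdot|$ for the Euclidean norm. Hessians are measured in operator norm, and
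$\|f\|_{C^2}:=\sup(|f|+|\nabla f|+\|\nabla^2f\|)$. For $S\subseteq\R^m$, the set $S^r$
is the closed $\ell_\infty$-neighborhood of $S$ of radius $r$. The coordinatewise
product is $\odot$. The function $\sign$ acts coordinatewise, with $\sign(0)=1$. We put
$u_\pm:=\max(\pm u,0)$.

Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless a subscript says
otherwise. In particular, they do not depend on $\xi$. The formula size $n$ is always
assumed large in terms of all constants, including $\xi$. If $\bar y(x)=\E[y\mid x]$,
then
\begin{equation}\label{eq:err}
\err_D(C)=\Pr[y=1]-\int_C\bar y\,d\gamma_d .
\end{equation}

\section{Hardness of Fitting Convex Sets}\label{sec:convex}

We reduce from the following problem.

\begin{definition}[Labeling problem]
A \emph{labeling problem of size $N$} consists of
\begin{itemize}
\item a probability density $\mu=e^{-V}$ on $\R^k$ with $k\le N$ and $V\in C^2$, such
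that the ball $\cB=\{p:|p|^2\le N\}$ has $\mu(\cB)\ge1-1/N$;
\item Borel sets $X_1,\dots,X_6\subseteq\R^k$, and Borel sets
$E_b\subseteq\bigcap_jX_j$ for $b\in\{\pm1\}^6$.
\end{itemize}
A \emph{solution} is a $C^2$ map $f:\R^k\to[-1,1]^6$ with $|f_j|=1$ on $X_j$ for all $j$
and $f\ne b$ on $E_b$ for all $b$. A point $p$ is \emph{bad} for a map
$F:\R^k\to[-1,1]^6$ if $p\in X_j$ and $|F_j(p)|<1/2$ for some $j$, or if
$p\in E_{\sign F(p)}$. The \emph{defect} of $F$ is the $\mu$-measure of its bad points.

The problem is \emph{explicit} if the following can be done in time $2^{O(N\log N)}$ for
every constant $\delta>0$, given any $2^{-\poly(N)}$-approximation of $p\in\cB$:
compute $V(p)$ to within $\delta$, and, unless $p$ lies in a fixed set of $\mu$-measure
$\delta$, decide which of the sets contain $p$.
\end{definition}

\begin{proposition}[Hard labeling problems]\label{prop:labeling}
Fix constants $\xi>0$ and $\rho\in(0,1)$. In time $2^{(\log n)^{1+\xi}}$ one can map
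$\varphi$ to an explicit labeling problem of size $N\in[\log n,(\log n)^{1+\xi}]$ with
$\|\nabla^2V\|\le\rho$, such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, there is a solution with
$|\nabla f_j|^2+\|\nabla^2f_j\|\le\rho$ everywhere, for all $j$;
\item otherwise, every $F$ with $2$-Lipschitz coordinates has defect $\Omega(\rho^7)$.
\end{enumerate}
\end{proposition}

The proof is in Section~\ref{sec:labeling}. We also use a classical theorem.

\begin{fact}[Pr\'ekopa \cite{Pre73}]\label{fact:prekopa}
If $G(x,z)\ge0$ is log-concave, then so is $z\mapsto\int G(x,z)\,dx$.
\end{fact}

\subsection{A Gadget of Small Gaussian Measure}

Let $\lambda$ be a large absolute constant, to be fixed in Lemma~\ref{lem:gadget}. Take
the labeling problem of Proposition~\ref{prop:labeling} with $\rho=10^{-4}/\lambda$. Put
\[
\Psi:=\log(\mu/\gamma_k),\qquad\text{so that}\qquad
\tfrac34I\preceq\nabla^2\Psi\preceq\tfrac54I .
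\]
We first bound $\Psi$ on $\cB$. Since $\|\nabla^2V\|\le1$, for every $p$ we have
$1=\int e^{-V}\ge\exp(-V(p)+|\nabla V(p)|^2/2)$. Hence $|\nabla V|^2\le2V$, and
$\sqrt V$ is $1$-Lipschitz. The ball $\cB$ has volume $e^{O(N)}$ and mass at least $1/2$,
so $V=O(N)$ at some point of $\cB$, and therefore on all of $\cB$. We can thus fix an
integer $S=O(N)$ with $S\ge N+7$ such that $|\Psi|\le S/2$ and $|\nabla\Psi|^2\le S$ on
$\cB$. Define
\[
a:=\sqrt S,\qquad \beta:=e^{-S}/a,\qquad
g(p):=\sqrt{2(S-\Psi(p))}\in[a,\sqrt3\,a]\quad(p\in\cB).
\]
Differentiating twice gives
\begin{equation}\label{eq:g}
0\preceq-a\nabla^2g=\frac ag\nabla^2\Psi+\frac a{g^3}\nabla\Psi\,\nabla\Psi^\top
\preceq\frac94I .
\end{equation}

The gadget lives in $\R^{k+7}$, with coordinates $(p,s,h)\in\R^k\times\R^6\times\R$. Let
$\zeta$ be uniform on $[-\frac1{60},\frac1{60}]^6$, and let $u$ be an independent
exponential variable of mean $1$. For $p\in\cB$, $z\in\R^6$ and a convex set $C$, let
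\[
P(p,z):=\big(p,\ z+\zeta,\ g(p)-u/a\big),\qquad \phi(p,z):=\Pr[P(p,z)\in C].
\]
The \emph{value} of $C$ and the target value are
\begin{align*}
\val(C)&:=\int_\cB\Big[\sum_j\Ind_{X_j}(p)\big(\phi(p,e_j)+\phi(p,-e_j)\big)
-12\,\phi(p,0)-\sum_b\Ind_{E_b}(p)\,\phi(p,b/6)\Big]d\mu(p),\\
v^*&:=\sum_j\mu(X_j\cap\cB).
\end{align*}
Define $\val_\lambda(C)$ in the same way, with the event $\{P(p,z)\in C,\ u\le\lambda\}$
in the definition of $\phi$. Then $|\val(C)-\val_\lambda(C)|\le88e^{-\lambda}$.

The key step is that the choices of a convex set between $e_j$ and $-e_j$ are described
by a Lipschitz function.

\begin{lemma}[Lipschitz separation]\label{lem:sep}
For every convex $C$ and every $j$, there is a $2$-Lipschitz $F_j:\R^k\to[-1,1]$ with
\[
\int_\cB\Big[\frac{1-F_j(p)}2\,\phi(p,e_j)+\frac{1+F_j(p)}2\,\phi(p,-e_j)\Big]d\mu
\le\int_\cB\phi(p,0)\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be the density of $\mathcal N(0,I_k/4)$. For $v\in\R^k$ put
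$I_v(z):=\int_\cB\phi(p,z)\kappa(v-p)\,d\mu(p)$. Up to a constant factor, $I_v(z)$ is the
integral over $(p,s,h)$ of
\[
\Ind_C(p,s,h)\,\Ind_\cB(p)\,\Ind\big[\|s-z\|_\infty\le\tfrac1{60}\big]\,\Ind[h\le g(p)]\,
\exp\big(ah-ag(p)-V(p)-2|p-v|^2\big).
\]
By \eqref{eq:g}, the function $g$ is concave, and the exponent is concave because
$\frac94+\frac14\le4$. So the integrand is log-concave in $(p,s,h,z)$. By
Fact~\ref{fact:prekopa}, $I_v$ is log-concave, and hence
$\min\{I_v(e_j),I_v(-e_j)\}\le I_v(0)$.

Let $F_j$ be the convolution of $\kappa$ with $v\mapsto\sign(I_v(e_j)-I_v(-e_j))$. It is
$2$-Lipschitz, since every unit directional derivative of $\kappa$ has $L_1$ norm at
most $2$. By Fubini's theorem, the left side of the claim equals
$\int\min\{I_v(e_j),I_v(-e_j)\}\,dv$, and the right side equals $\int I_v(0)\,dv$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\varphi$ is unsatisfiable, every convex $C$ has $\val(C)\le v^*-\Omega(\rho^7)$.
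\end{lemma}

\begin{proof}
Take $F=(F_1,\dots,F_6)$ from Lemma~\ref{lem:sep}. For fixed $p$ and $j$, abbreviate
$w_\pm=(1\pm F_j(p))/2$ and $\phi_\pm=\phi(p,\pm e_j)$, and set
\[
m_j:=w_+(1-\phi_+)+w_-(1-\phi_-),\qquad x_j:=w_-\phi_++w_+\phi_- .
\]
Both are nonnegative, and $\phi_++\phi_-=1-m_j+x_j$. Lemma~\ref{lem:sep} gives
$12\int_\cB\phi(p,0)\,d\mu\ge2\sum_j\int_\cB x_j\,d\mu$. Therefore
\begin{equation}\label{eq:deficit}
v^*-\val(C)\ge\int_\cB\Big[\sum_j\Ind_{X_j}(m_j+x_j)+\sum_b\Ind_{E_b}\,\phi(p,b/6)\Big]d\mu .
\end{equation}
We claim that the integrand is at least $1/2$ at every bad point. First,
$m_j+x_j\ge2\min(w_+,w_-)=1-|F_j|$, which handles points $p\in X_j$ with $|F_j(p)|<1/2$.
Next, suppose that $p\in E_b$ with $b=\sign F(p)$. Then $1-\phi(p,b_je_j)\le2m_j$ for
each $j$. When the same $(\zeta,u)$ is used, $P(p,b/6)$ is the average of the six points
$P(p,b_je_j)$. Convexity and a union bound give $\phi(p,b/6)\ge1-2\sum_jm_j$, and the
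claim follows.

The bad points in $\cB$ have measure at least $\Omega(\rho^7)-1/N$, so
\eqref{eq:deficit} proves the lemma.
\end{proof}

\begin{lemma}[Completeness]\label{lem:complete}
If $\varphi$ is satisfiable, there is an intersection $Q$ of $2^{O(N\log N)}$ halfspaces
with $\val_\lambda(Q)\ge v^*-6e^{-\lambda}$ and $\gamma_{k+7}(Q^c)=O_\lambda(\beta)$.
\end{lemma}

\begin{proof}
Let $f$ be the solution from Proposition~\ref{prop:labeling}. Define
\[
\Phi(p,s):=30\lambda\max_{b\in\{\pm1\}^6}\Big[0.9-\langle b,s\rangle
-3\sum_j\big(b_jf_j(p)\big)_-^3\Big],\qquad
\Theta:=\frac{h_+^2}2+\Psi(p)+\Phi(p,s)-S .
\]
For fixed $b$, the $p$-dependent part of $\Phi$ has Hessian of norm at most
$90\lambda\cdot36\rho<3/4$. So $\Theta$ is a maximum of convex functions and is convex.

At a point $P(p,z)$ with $u\le\lambda$ we have $h>0$ and
\begin{equation}\label{eq:height}
h^2/2+\Psi(p)-S=-ug(p)/a+u^2/(2S)\in[-2\lambda,0].
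\end{equation}
Since $|\langle b,\zeta\rangle|\le0.1$, we can bound $\Phi$ at these points as follows.
\begin{itemize}
\item If $p\in X_j$ and $z=f_j(p)e_j$, every term of the maximum is nonpositive. Hence
$\Theta\le0$.
\item If $z=0$, the term $b=\sign f(p)$ gives $\Phi\ge24\lambda$. Hence
$\Theta\ge2\lambda$.
\item If $p\in E_{b'}$ and $z=b'/6$, the term $b=f(p)\ne b'$ gives
$\Phi\ge30\lambda(0.8-2/3)=4\lambda$. Hence $\Theta\ge2\lambda$.
\end{itemize}
On $\cB\times[-2,2]^6\times[0,2a]$, all subgradients of $\Theta$ have norm
$O(\lambda a)$. Choose a net of this region with mesh a small multiple of
$1/(\lambda a)$. At each net point take a supporting affine function of $\Theta$, and
let $Q$ be the set on which all these functions are nonpositive. Then $Q$ has
$2^{O(N\log N)}$ facets, contains $\{\Theta\le0\}$, and contains no point of the region
with $\Theta\ge2\lambda$. Thus $\val_\lambda(Q)\ge(1-e^{-\lambda})v^*$.

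It remains to bound $\gamma_{k+7}(\Theta>0)$. Put $H=S-\Psi-\Phi$. For a standard
Gaussian $h$, the probability that $h_+^2/2>H$ is always at most $e^{-H}$, and it is at
most $2e^{-H}/a$ when $H\ge S/8$. Since $e^\Psi\gamma_k=\mu$,
\[
\gamma_{k+7}(\Theta>0)\le e^{-S}\,\E_{p\sim\mu,\,s\sim\gamma_6}
\Big[e^{\Phi}\big(2/a+\Ind[H<S/8]\big)\Big].
\]
We have $\Phi\le30\lambda(1+\|s\|_1)$, and $H<S/8$ requires $p\notin\cB$ or
$\Phi>3S/8$. As $\mu(\cB^c)\le1/N$, the right side is $O_\lambda(\beta)$.
\end{proof}

We now express the value as a Gaussian correlation.

\begin{lemma}[The gadget]\label{lem:gadget}
There are an absolute constant $\eta>0$, a number $v$, and a function
$y_0:\R^{k+7}\to[-1,1]$ with $\gamma_{k+7}(y_0\ne0)=O(\beta)$, such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, some intersection $Q$ of $2^{O(N\log N)}$ halfspaces
has $\gamma_{k+7}(Q^c)=O(\beta)$ and $\int_Qy_0\,d\gamma_{k+7}\ge\beta v$;
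\item otherwise, every convex $C$ has $\int_Cy_0\,d\gamma_{k+7}\le\beta(v-\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\lambda$ so large that the gap $\Omega(\lambda^{-7})$ of Lemma~\ref{lem:sound}
exceeds $100e^{-\lambda}$. Let $p\sim\mu$, and let $z$ be one of the finitely many points
used in $\val$. On the event $\{p\in\cB,\ u\le\lambda\}$, the point $P(p,z)$ has density
$30^6a\,e^{-u}\mu(p)$. By \eqref{eq:height}, the Gaussian density at the same point is
\[
(2\pi)^{-1/2}\gamma_6(s)\,\mu(p)\,e^{-S}\exp\big(ug(p)/a-u^2/(2S)\big).
\]
The ratio of the two densities is $\Theta(1/\beta)$. Hence, for a small absolute constant
$c>0$, the signed measure $c\beta\,\val_\lambda$ has a density $y_0$ with respect to
$\gamma_{k+7}$ that is bounded by $1$ and supported on a set of measure $O(\beta)$. Take
$v=c(v^*-6e^{-\lambda})$ and $\eta=6ce^{-\lambda}$, and apply Lemmas~\ref{lem:sound}
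and~\ref{lem:complete}.
\end{proof}

\subsection{Filling Gaussian Space with Copies of the Gadget}

Put $k'=k+7\le S$ and $d=S^2$. Let $U_1,U_2,\dots$ be independent Haar-random
$k'\times d$ matrices with orthonormal rows, and let $x\sim\gamma_d$.

\begin{lemma}[Copies rarely overlap]\label{lem:overlap}
If $\gamma_{k'}(A)=O(\beta)$, then $\Pr_{U_1,U_2,x}[U_1x\in A,\ U_2x\in A]=O(\beta^2)$.
\end{lemma}

\begin{proof}
The events $|U_ix|^2>20S$ and $|x|^2\notin[d/2,2d]$ have probability at most $\beta^2$,
so we may discard them. Condition on $x$, and let $r=|x|^2\in[d/2,2d]$. Then $U_1x$ and
$U_2x$ are independent, and each has density
\[
\frac{\Gamma(d/2)}{\Gamma((d-k')/2)\,(\pi r)^{k'/2}}
\Big(1-\frac{|w|^2}r\Big)_+^{(d-k'-2)/2}
\le\Big(\frac d{2\pi r}\Big)^{k'/2}\exp\Big(-\frac{(d-k'-2)|w|^2}{2r}\Big).
\]
For $|w|^2\le20S$, this is at most $\gamma_{k'}(w)\exp(O(1+|r-d|/\sqrt d))$. The square
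of the last factor has expectation $O(1)$, because $r$ is a $\chi^2_d$ variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Proposition~\ref{prop:labeling} with $\xi/3$ in place of $\xi$. Let $\theta>0$ be a
small absolute constant and $M=\lfloor\theta/\beta\rfloor$. Let $\bar y(x)$ be
$\sum_{i\le M}y_0(U_ix)$ clipped to $[-1,1]$, and label $x$ by a random sign of mean
$\bar y(x)$.

Let $A=\{y_0\ne0\}$, together with $Q^c$ if $\varphi$ is satisfiable. Let $n(x)$ count
the indices $i\le M$ with $U_ix\in A$. By Lemma~\ref{lem:overlap} and Markov's
inequality, with probability $0.99$ over the $U_i$ we have
$\E_x[n(x)(n(x)-1)]=O(\theta^2)$. Clipping changes the sum by at most $n(x)(n(x)-1)$.

Suppose that $\varphi$ is unsatisfiable, and let $C\subseteq\R^d$ be convex. Every slice
of $C$ parallel to the row space of $U_i$ is convex. So Lemma~\ref{lem:gadget} gives
$\int_Cy_0(U_ix)\,d\gamma_d\le\beta(v-\eta)$ for each $i$, and
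\[
\int_C\bar y\,d\gamma_d\le M\beta(v-\eta)+O(\theta^2).
\]
Suppose that $\varphi$ is satisfiable, and let $C^*=\{x:U_ix\in Q\text{ for all }i\le M\}$.
This is an intersection of $K=2^{O(N\log N)}$ halfspaces. Pointwise,
$\sum_i|y_0(U_ix)|\,|\Ind_{C^*}(x)-\Ind_Q(U_ix)|\le n(x)(n(x)-1)$. Hence
\[
\int_{C^*}\bar y\,d\gamma_d\ge M\beta v-O(\theta^2).
\]
The two bounds differ by at least $\theta\eta/2-O(\theta^2)$, which is a positive
absolute constant for small $\theta$. By \eqref{eq:err}, this is the gap in error. Let
$\eps_0$ be one tenth of it.

Finally we account for finite precision. Changing $V$ by at most $\delta$ changes the
variable $u$, as a function of $(p,h)$, by $O(\delta)$. So explicitness lets us evaluate
$y_0$ with error $O(\delta\beta)$ in $L_1(\gamma_{k'})$, in time $2^{O(N\log N)}$, from
$\poly(N)$ bits of $x$ and of the $U_i$. This changes $\bar y$ by $O(\delta)$ in
$L_1(\gamma_d)$. We let $D$ be defined by the computed labels, with $\delta$ a small
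constant. To set $\alpha$, estimate $\Pr[y=1]$ by sampling and $v^*$ by a Riemann sum.
Since $d=\Theta(N^2)$ and $M=2^{O(N)}$, the bounds on $d$, $K$, the circuit size and the
run-time follow.
\end{proof}

\begin{remark}[Deterministic labels]\label{rem:boolean}
Add a coordinate $x_{d+1}$. For a large constant $L$, let the label be $+1$ exactly when
the fractional part of $Lx_{d+1}$ is below $(1+\bar y(x))/2$. A convex set meets each
line in the new direction in an interval, so its error is within $O(1/L)$ of its error
under the random labels. Its slices at fixed $x_{d+1}$ are convex, so the optimum is
unchanged up to $O(1/L)$. Thus the time bound in Corollary~\ref{cor:main}(1) also
applies to estimating, within $\eps_0$, the Gaussian distance from a given Boolean
function to the nearest convex set.
\end{remark}

\section{Hard Labeling Problems}\label{sec:labeling}

In this section we prove Proposition~\ref{prop:labeling}. We start from a constraint
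satisfaction problem that is drawn on a torus with short wires.

\begin{definition}[Grid instance]
A \emph{grid instance} of dimension $m$ and width $\Delta$, where
$m\le2^{\sqrt\Delta}$, consists of the following.
\begin{itemize}
\item An integer $2\le q\le\Delta$ and a matrix $B\in\Z^{m\times J}$ with
$J\le\Delta m$, whose rows and columns have $\ell_1$ norm at most $\Delta$. We put
$\Lambda=q\Z^m+B\Z^J$ and $\Gamma=\Z^m/\Lambda$. The \emph{grid graph} on $\Gamma$ is the
quotient of the nearest-neighbor graph on $\Z^m$.
\item A set $\Omega\subseteq\Gamma$ of \emph{terminals} with
$|\Omega|\ge2^{-\Delta}|\Gamma|$, and a set $A_\omega\subseteq\{\pm1\}^3$ for each
$\omega\in\Omega$.
\item For each of two \emph{sides} $+$ and $-$, a family of vertex-disjoint connected
subgraphs of the grid graph, called \emph{nets}, that covers $\Omega$. Each net contains
a terminal, has at most $\Delta$ vertices, and has maximum degree $O(1)$.
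\end{itemize}
An \emph{assignment} gives each net a vector in $\{\pm1\}^3$. It satisfies $\omega$ if
the vectors $b_+,b_-$ of the two nets through $\omega$ have $b_+\odot b_-\in A_\omega$.
\end{definition}

\begin{proposition}[A local PCP]\label{prop:pcp}
There is an absolute constant $\delta_0>0$ such that, for every constant $\xi>0$, one can
map $\varphi$ in time $2^{(\log n)^{1+\xi}}$ to a grid instance with
$\log n\le m\le(\log n)^{1+\xi}$ and $\Delta\le(\log n)^\xi$. If $\varphi$ is
satisfiable, some assignment satisfies all terminals. Otherwise, every assignment
violates at least a $\delta_0$ fraction of them.
\end{proposition}

The proof is in Section~\ref{sec:pcp}. Fix such an instance. Note that $\Delta\to\infty$
with $n$, and that $\|B\|\le\Delta$. Fix also a smooth nondecreasing function $\psi$
that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. We need cutoff functions whose
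derivatives do not grow with the dimension.

\begin{lemma}[Cutoffs]\label{lem:cutoff}
For every $S\subseteq\R^m$ there is a function $\chi_S:\R^m\to[0,1]$ with
$\|\chi_S\|_{C^2}=O(1)$ that equals $1$ on $S^{0.2}$ and $0$ outside $S^{0.3}$. The
construction commutes with translations by $\Z^m$.
\end{lemma}

A proof is given in Appendix~\ref{app:smooth}.

\subsection{A Smooth Measure along the Nets}

Let $Y=\R^m/\Lambda$. Let $T_0$ be the set of terminals, and let $T_\pm$ be the union of
the nets of side $\pm$, with edges drawn as unit segments. We view these sets as
$\Lambda$-periodic subsets of $\R^m$. Distinct nets of one side are at
$\ell_\infty$-distance at least $1$.

Let $W(u)=\Delta\,\psi(10\,\dist(u,\Z))$ and
$Z_1=\int_{-0.2}^{0.2}e^{-W}\in[0.2,0.4]$. Let $\zeta\in\R^m$ have independent
coordinates with density $e^{-W}/Z_1$ on $[-0.2,0.2]$. The potential $\sum_iW(v_i)$ has a
well at every grid point. For $T\in\{T_0,T_+,T_-\}$, the following correction suppresses
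the wells outside $T$ and removes the barriers along the edges of $T$:
\[
U_T(v):=\Delta^2\big(1-\chi_T(v)\big)
-\sum_{e=[c,c+e_i]\subseteq T}W(v_i)\,\Ind[c_i\le v_i\le c_i+1]\,\chi_e(v).
\]
Each summand is smooth, because $W$ vanishes near the integers. If $v\in e^{0.3}$, then
every grid point nearest to $v$ is an endpoint of $e$. So only $O(1)$ summands are
nonzero at any point, and $\|U_T\|_{C^2}=O(\Delta^2)$.

A real coordinate $t$ selects the side. With $\ell:=\Delta^3$, put
\[
H_t(v):=\sum_iW(v_i)+\big(1-\psi(|t|/\ell)\big)U_{T_0}(v)+\psi(|t|/\ell)\,U_{T_{\sign t}}(v),
\qquad \nu_t(dv):=\frac{e^{-H_t(v)}\,dv}{|\Omega|\,Z_1^m}.
\]
Here $\nu_t$ is a measure on $Y$. Write $T(t)=T_0$ for $|t|\le\ell$, and
$T(t)=T_{\sign t}$ otherwise.

\begin{lemma}\label{lem:nu}
The measures $\nu_t$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every $t$, the law of $\omega+\zeta$, with $\omega$ uniform in $\Omega$, is at
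most $\nu_t$.
\item For an edge $e=[c,c+e_i]$, let $\lambda_e$ be the law of $c+\zeta+se_i$ with $s$
uniform on $[0,1]$. If $\pm t\ge2\ell$, then
$|\Omega|^{-1}\sum_e\lambda_e\le O(1)\,\nu_t$, where $e$ runs over the edges of the nets
of side $\pm$.
\item We have $\nu_t(Y)=O(1)$ for $|t|\le\ell$, and $\nu_t(Y)=O(\Delta)$ for all $t$.
Also, $\nu_t(Y\setminus T(t)^{0.3})\le e^{-\Delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) All three corrections are nonpositive on $T_0^{0.2}$.

(b) The measure $\lambda_e$ is supported on $e^{0.2}$. Its density there is
$Z_1^{1-m}\exp(-\sum_{j\ne i}W(v_j))$ times the density of $c_i+\zeta_i+s$ at $v_i$. The
last factor is at most $1$. When $v_i\notin[c_i,c_i+1]$, it is at most $e^{-W(v_i)}$ by
the monotonicity of $\psi$. So the density of $\lambda_e$ is at most $Z_1^{-m}e^{-H_t}$.
Each point lies in $O(1)$ of the sets $e^{0.2}$.

(c) We have $\int_{-1/2}^{1/2}e^{-W}\le Z_1+e^{-\Delta}$ and $(1+5e^{-\Delta})^m\le2$. On
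the unit cube centered at a vertex of $T(t)$, the function $H_t$ is at least the sum of
$W(v_i)$ over all but a fixed set of $O(1)$ indices. So this cube has measure
$O(1/|\Omega|)$. These cubes cover $T(t)^{0.3}$. There are $|\Omega|$ of them when
$|t|\le\ell$, and at most $\Delta|\Omega|$ in general. Outside $T(t)^{0.3}$ we have
$H_t=\sum_iW(v_i)+\Delta^2$, so the measure there is at most
$2e^{-\Delta^2}|\Gamma|/|\Omega|\le e^{-\Delta}$.
\end{proof}

\subsection{Moving to Euclidean Space}

Let $m_1=m+J$. Write $z\in\mathbb C^{m_1}$ in polar coordinates, with radii $r_j$ and
angles $\alpha=(\alpha',\alpha'')\in(\R/\Z)^m\times(\R/\Z)^J$. The angles determine the
point
\[
v(\alpha):=q\alpha'-B\alpha''\in Y .
\]
Conversely, for $v\in\R^m$ and $\theta\in(\R/q\Z)^J$, let $z(v,\theta,r)$ be the point
with radii $r$ and angles $((v+B\theta)/q,\ \theta)$. These angles are mapped to $v$. If
$\theta$ is uniform, their law depends only on $v\bmod\Lambda$, because a shift of $v$ by
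$B\theta_0$ with $\theta_0\in\Z^J$ is absorbed by a shift of $\theta$. If $v$ is also
uniform on $Y$, the angles are uniform.

\begin{lemma}[Extension]\label{lem:extend}
There is a linear map $\cE$ from $C^2$ functions on $Y$ to $C^2$ functions on
$\mathbb C^{m_1}$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\cE f(z)=f(v(\alpha))$ whenever all $r_j\ge1$.
\item $|\cE f|\le\sup|f|$, \ $|\nabla\cE f|\le O(\Delta)\sup|\nabla f|$, \ and \
$\|\nabla^2\cE f\|\le O(\Delta^2)\sup\|\nabla^2f\|$.
\item For any fixed radii, the mean of $e^{-\cE f}$ over the angles is at most the mean
of $e^{-f}$ over $Y$.
\end{enumerate}
\end{lemma}

A proof is given in Appendix~\ref{app:smooth}. Let $\varrho$ be the law of $m_1$
independent radii, each with density proportional to
\[
r\exp\big(-\Delta[\psi(2r)(r-2)^2+1-\psi(2r)]\big).
\]
Each radius lies in $[1,3]$ except with probability $e^{-0.9\Delta}$. Define the weight
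\[
w(t):=(1+t^2)\,e^{-t^2/\ell^2}.
\]
It has total mass $\Theta(\ell^3)$, but only $O(1)$ of this lies in the neck $|t|\le2$.

A \emph{block} is a pair $(t,z)$, which we place at the point $(t,\Delta^2z)$ of
$\R^{1+2m_1}$. All gradients, Hessians and Lipschitz constants below refer to this
placement. The block measure is
\[
\mu_0:=\frac{|\Gamma|}{|\Omega|\,Z_1^m}\;e^{-\cE H_t(z)}\;w(t)\,dt\;\varrho(dr)\;d\alpha .
\]
On the region where all radii are at least $1$, it is the image of
\begin{equation}\label{eq:disint}
w(t)\,dt\;\nu_t(dv)\;d\theta\;\varrho(dr)
\end{equation}
under $(t,v,\theta,r)\mapsto(t,z(v,\theta,r))$. Here $d\alpha$ and $d\theta$ are uniform
probability measures.

The log-density of $\mu_0$ has Hessian of norm $O(1)$. Indeed, $(\log w)''=O(1)$. Before
scaling, Lemma~\ref{lem:extend}(b) bounds the $zz$-, $tz$- and $tt$-parts of the Hessian
of $\cE H_t$ by $O(\Delta^4)$, $O(\Delta^3/\ell)$ and $O(\Delta^2/\ell^2)$, and the
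radial potential contributes $O(\Delta)$ to the $zz$-part.

Call a block \emph{regular} if all its radii lie in $[1,3]$ and
$v(\alpha)\in T(t)^{0.3}$. By Lemmas~\ref{lem:nu} and~\ref{lem:extend}(c), the total mass
$Z$ of $\mu_0$ lies between $\Omega(\ell^3)$ and $O(\Delta\ell^3)$. By the same lemmas,
\begin{equation}\label{eq:masses}
\mu_0(\text{not regular, or }|t|>\ell\Delta)\le e^{-\Delta/2},\qquad
\mu_0(|t|\le t_0)=O(t_0^3)\quad\text{for }1\le t_0\le\ell .
\end{equation}

\subsection{The Product Construction}

Choose an integer $R\in[Z,2Z]$, and let $\mu:=(\mu_0/Z)^{\otimes R}$. A point is a tuple
$p=(p_1,\dots,p_R)$ of blocks $p_c=(t_c,z_c)$. The log-density of $\mu$ has Hessian of
norm $O(1)$. By \eqref{eq:masses}, the size conditions of a labeling problem hold with
$N=m\Delta^{O(1)}$.

We index the six coordinates of a labeling by the pairs $(\pm,i)$ with $i\le3$. Call a
block \emph{outer} if it is regular and $|t|\ge2$. The sets are as follows.
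\begin{itemize}
\item $X_{+,i}$ consists of the points whose blocks are all regular and have
$t\notin(-2,-1)$.
\item $X_{-,i}$ consists of the points whose blocks are all regular and have
$t\notin(1,2)$.
\item A \emph{test point} has one regular block with $|t|\le1$, and all its other blocks
are outer. The special block has $v(\alpha)\in\{\omega\}^{0.3}$ for a unique terminal
$\omega$. The set $E_{(b_+,b_-)}$ consists of the test points for which
$b_+\odot b_-\notin A_\omega$.
\end{itemize}

\begin{lemma}[Completeness]\label{lem:prod-complete}
If some assignment satisfies all terminals, there is a solution with
$\|f_{\pm,i}\|_{C^2}=O(1)$.
\end{lemma}

\begin{proof}
Let $S$ be the union of the nets of side $\pm$ whose $i$th bit is $+1$, and put
$\tau_i^\pm=\cE(2\chi_{S^{0.1}}-1)$. Suppose that all radii are at least $1$ and that
$v(\alpha)$ is within $\ell_\infty$-distance $0.3$ of a net of side $\pm$. Then
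$\tau_i^\pm$ is the $i$th bit of that net. On a block, define
\[
\sigma_{+,i}:=\psi(t+3)\,\tau_i^++(1-\psi(t+3))\,\tau_i^-,\qquad
\sigma_{-,i}:=\psi(t)\,\tau_i^++(1-\psi(t))\,\tau_i^- .
\]
These functions take values in $[-1,1]$ and have $C^2$ norm $O(1)$. Set
\[
f_{\pm,i}(p):=\prod_{c=1}^R\cos\vartheta_{\pm,i}(p_c),\qquad
\vartheta_{\pm,i}:=\tfrac\pi2(1-\sigma_{\pm,i}).
\]
A factor equals $\sigma_{\pm,i}(p_c)$ whenever that value is $\pm1$. So $|f_{\pm,i}|=1$
on $X_{\pm,i}$. An outer block contributes the same sign to $f_{+,i}$ and to $f_{-,i}$.
At a test point, therefore, $f_+\odot f_-$ is the product of the vectors of the two nets
through $\omega$, which lies in $A_\omega$. Thus $f$ is a solution.

To bound the derivatives, drop the subscripts and write
$f(p)=\E_\epsilon\cos(\sum_c\epsilon_c\vartheta(p_c))$ with independent uniform signs
$\epsilon_c$. For a unit vector $x=(x_1,\dots,x_R)$ we have
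\[
\E_\epsilon\Big(\sum_c\epsilon_c\,\partial_{x_c}\vartheta(p_c)\Big)^2
=\sum_c\big(\partial_{x_c}\vartheta(p_c)\big)^2=O(1),\qquad
\sum_c\big|\partial_{x_c}^2\vartheta(p_c)\big|=O(1).
\]
Hence $\partial_xf$ and $\partial_x^2f$ are $O(1)$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:prod-sound}
Suppose that every assignment violates a $\delta_0$ fraction of the terminals. For every
constant $L\ge1$ and all large $n$, every $F$ with $L$-Lipschitz coordinates has defect
$\Omega(L^{-14})$.
\end{lemma}

The proof has three steps. We restrict $F$ to a typical block, where it has constant
energy with respect to the unnormalized measure $\mu_0$. Outside the neck $\mu_0$ is
heavy, so the restriction is nearly constant along each net. Inside the neck, the sets
$X_{\pm,i}$ keep its sign from changing.

\begin{proof}
Let $\eta$ be the defect of $F$, and let $t_0\ge2$ be a constant to be chosen.

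\emph{Step 1: restricting to one block.}
Choose $c\le R$ uniformly, and draw the other blocks independently from $\mu_0/Z$. Let
$G=(G_+,G_-)$ be the resulting function of block $c$. Call a block bad if it completes
the others to a bad point for $F$. Let $n_0(p)$ count the blocks of $p$ with
$|t|\le t_0$. By \eqref{eq:masses}, $n_0$ is binomial with mean $O(t_0^3)$. Using the
Frobenius norm for the Jacobians, we get
\begin{align*}
\E\int\|\nabla G\|^2d\mu_0&=\frac ZR\,\E_\mu\|\nabla F\|^2\le6L^2,\\
\E\,\mu_0(\text{bad},\ |t|\le t_0)&=\frac ZR\,\E_\mu[\Ind_{\rm bad}\,n_0]
\le\sqrt{\eta\,\E n_0^2}=O(t_0^3\sqrt\eta).
\end{align*}
The other blocks are all outer with probability at least $(1-O(1)/Z)^R=\Omega(1)$. By
Markov's inequality, we can fix $c$ and outer values of the other blocks such that
\begin{equation}\label{eq:restricted}
\int\|\nabla G\|^2d\mu_0=O(L^2),\qquad
\mu_0(\text{bad},\ |t|\le t_0)=O(t_0^3\sqrt\eta).
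\end{equation}

\emph{Step 2: decoding the nets.}
Independently draw a uniform terminal $\omega$, the noise $\zeta$, a uniform $\theta$,
radii $r\sim\varrho$ conditioned to lie in $[1,3]^{m_1}$, and a uniform
$t_1\in[2\ell,3\ell]$. Put $z=z(\omega+\zeta,\theta,r)$. By Lemma~\ref{lem:nu}(a) and
\eqref{eq:disint},
\begin{equation}\label{eq:dom}
w(t)\,dt\otimes\mathrm{law}(z)\le2\mu_0 .
\end{equation}
For $v\in Y$ let $\bar G(t,v)=\E_\theta\,G(t,z(v,\theta,r))$. Fix a terminal $\omega_a$
in each net $a$. If $a$ is on side $\pm$, assign to it the vector
$\sign\bar G_\pm(\pm t_1,\omega_a+\zeta)$. This assignment depends only on
$(t_1,\zeta,r)$.

Let $a$ be the net of side $+$ through $\omega$. We compare $G_+(t_0,z)$ with
$\bar G_+(t_1,\omega_a+\zeta)$ in three moves. First we move along $t$. By the
Cauchy--Schwarz inequality, \eqref{eq:restricted} and \eqref{eq:dom},
\[
\E|G_+(t_0,z)-G_+(t_1,z)|^2
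\le\int_{t_0}^{3\ell}\frac{dt}{w(t)}\cdot2\int\|\nabla G\|^2d\mu_0=O(L^2/t_0).
\]
Next we average over $\theta$. The law of $t_1$ is at most $O(\ell^{-3})\,w(t)\,dt$, and
$\theta\mapsto\Delta^2z(v,\theta,r)$ is $O(\Delta^3)$-Lipschitz. The Poincar\'e
inequality on $(\R/q\Z)^J$ has constant at most $q^2\le\Delta^2$, so
\[
\E|G_+(t_1,z)-\bar G_+(t_1,\omega+\zeta)|^2
\le O(\Delta^8)\,\E\|\nabla G(t_1,z)\|^2=O(\Delta^8L^2/\ell^3).
\]
Finally we move from $\omega$ to $\omega_a$ along a path in $a$. The path has at most
$\Delta$ edges, and each net has at most $\Delta$ terminals. Also
$|\partial_{v_i}\bar G|^2\le O(\Delta^4)\,\E_\theta\|\nabla G\|^2$ almost everywhere. By
Lemma~\ref{lem:nu}(b) and \eqref{eq:disint},
\[
\E|\bar G_+(t_1,\omega+\zeta)-\bar G_+(t_1,\omega_a+\zeta)|^2
\le\frac{\Delta^2}{|\Omega|}\sum_{e=[c',c'+e_i]}
\E_{t_1,r}\int|\partial_{v_i}\bar G_+|^2d\lambda_e=O(\Delta^6L^2/\ell^3).
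\]
Recall that $\ell^3=\Delta^9$. The same estimates hold on side $-$. So, except with
probability $O(L^2/t_0+L^2/\Delta)$, both nets $a_\pm$ through $\omega$ satisfy
\begin{equation}\label{eq:close}
\big|G_\pm(\pm t_0,z)-\bar G_\pm(\pm t_1,\omega_{a_\pm}+\zeta)\big|<1/4 .
\end{equation}

\emph{Step 3: crossing the neck.}
Let $I$ be the set of $t\in[-t_0,t_0]$ for which $(t,z)$ is bad. Since $w\ge1/e$ on this
interval, \eqref{eq:restricted} and \eqref{eq:dom} show that $I$ has length less than
$1/(4L)$ except with probability $O(Lt_0^3\sqrt\eta)$. Suppose that this bound and
\eqref{eq:close} both hold.

Every block $(t,z)$ is regular. For $t\in[-1,t_0]$, the completed point therefore lies in
$X_{+,i}$. If $|G_{+,i}(t,z)|\le1/4$ for some such $t$, then $I$ would contain an
interval of length $1/(4L)$. Hence $|G_{+,i}|>1/4$ throughout $[-1,t_0]$. By continuity
and \eqref{eq:close}, $\sign G_+(t,z)$ equals the vector assigned to $a_+$ on this whole
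interval. Likewise, $\sign G_-(t,z)$ equals the vector assigned to $a_-$ on $[-t_0,1]$.
Some $t\in[-1,1]$ is not in $I$, and it gives a test point for $\omega$ that is not bad.
So $\omega$ is satisfied.

Averaging over the assignment, we obtain
$\delta_0\le O(L^2/t_0+L^2/\Delta+Lt_0^3\sqrt\eta)$. Taking $t_0$ to be a large multiple
of $L^2$ gives $\eta=\Omega(L^{-14})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:labeling}]
Apply Proposition~\ref{prop:pcp} with a small enough multiple of $\xi$, build the product
above, and dilate space by a factor $O(\rho^{-1/2})$. This brings the derivative bounds
on $V$ and in Lemma~\ref{lem:prod-complete} down to $\rho$, and it multiplies $N$ by a
constant. A $2$-Lipschitz function after the dilation is $O(\rho^{-1/2})$-Lipschitz
before it. So Lemma~\ref{lem:prod-sound} gives defect $\Omega(\rho^7)$.

It remains to check explicitness. The cutoffs are sums of $2^{O(N\log N)}$ explicit
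terms. The function $\cE H_t$, and the mass $Z$ up to a negligible tail, are integrals in
dimension at most $N$. They can be computed to relative or additive error $1/\poly(N)$,
as needed, by Riemann sums of mesh $1/\poly(N)$. Membership in the sets is decided by
comparing the $t_c$, the radii and the coordinates of $v(\alpha)$ with multiples of
$0.1$. Since $V$ is $\poly(N)$-Lipschitz on $\cB$, some comparison is within $2^{-N}$ of
a tie only with probability $o(1)$.
\end{proof}

\section{A PCP That Is Local on a Torus}\label{sec:pcp}

In this section we prove Proposition~\ref{prop:pcp}. We use the following standard
results.

\begin{fact}[PCP theorem with bounded occurrence \cite{ALMSS98,PY91,Fei98}]\label{fact:pcp}
There is a polynomial-time reduction from 3SAT to 3SAT that preserves satisfiability and
outputs formulas in which each variable occurs at most five times. It maps unsatisfiable
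formulas to formulas with an \emph{$\Omega(1)$ gap}, meaning that every assignment
violates an $\Omega(1)$ fraction of the clauses.

Moreover, in any 3CNF formula one can replace the occurrences of each variable by fresh
copies, tied by equalities along a constant-degree expander. This preserves
satisfiability, loses at most a constant factor in the gap, and leaves $O(1)$ occurrences
per variable.
\end{fact}

\begin{fact}[Rearrangeability \cite{Ben64}]\label{fact:benes}
Every permutation of $\F_q^{m_0}$ is a composition of $2m_0-1$ permutations, each of
which changes only one fixed coordinate. They can be found in time $\poly(q^{m_0})$.
\end{fact}

\begin{fact}[Parallel repetition \cite{DS14}]\label{fact:rep}
If a projection game has value at most $1-\delta$, its $u$-fold repetition has value at
most $(1-\delta^2/16)^u$.
\end{fact}

\begin{fact}[Assignment testers \cite{BGHSV06,Din07}]\label{fact:tester}
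A circuit can be mapped in polynomial time to a 3CNF formula on its inputs and some new
variables, with the following properties. Every accepted input extends to a satisfying
assignment. If an input has relative distance at least $\delta$ from all accepted inputs,
every extension violates an $\Omega(\delta)$ fraction of the clauses.
\end{fact}

\subsection{Routing on a Cayley Graph}

Apply Fact~\ref{fact:pcp} to $\varphi$, and let $n_1\in[n,\poly(n)]$ be the number of
variables plus clauses in the result. Fix a large integer constant $\tau$. For a prime
$q$ put $h=\lfloor q/(2\tau)\rfloor$ and $m_0=h^\tau$. Take the least $q$ with
$m_0\ge\log_2n_1$, so that $q=\Theta_\tau((\log n)^{1/\tau})$. Since $q$ is large in
terms of $\tau$, all exponents written as $O(1)$ below are independent of $\tau$.

Let $\cR$ be the code of polynomials on $\F_q^\tau$ with individual degrees less than
$h$. Let $\Gamma_0$ be the quotient of $\F_q^{\F_q^\tau}$ by the dual code $\cR^\perp$. A
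\emph{step} is a vector $\beta e_z\in\Gamma_0$ with $\beta\in\F_q$ and $z\in\F_q^\tau$,
and a \emph{random step} has uniform $(\beta,z)$. We need four properties.
\begin{enumerate}[label=(G\arabic*)]
\item The vectors $e_z$ with $z\in\{0,\dots,h-1\}^\tau$ form a basis of $\Gamma_0$, by
interpolation.
\item The random-step operator $P$ has its nontrivial eigenvalues in $[0,1/2]$. Indeed,
the characters of $\Gamma_0$ are indexed by $f\in\cR$, with eigenvalue $\Pr_z[f(z)=0]$,
and $\deg f<q/2$.
\item For all $z,z'$ we have $e_z=-\sum_{j\in\F_q\setminus\{0\}}e_{z+jz'}$. Indeed, a
univariate polynomial of degree less than $q-1$ sums to zero over $\F_q$.
\item The space $\cR^\perp$ is spanned by bases of the Reed--Solomon parity checks on the
axis-parallel lines. Lifting their entries to $\{0,\dots,q-1\}$ gives a matrix $B_0$ with
$\Gamma_0=\Z^{q^\tau}/(q\Z^{q^\tau}+B_0\Z^{J_0})$ and $J_0\le\tau q^\tau$. Its rows and
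columns have $\ell_1$ norm at most $\tau q^2$.
\end{enumerate}

\begin{lemma}[Routing]\label{lem:route}
There is a system of constraints on symbols of $O(m_0)$ bits, with one symbol for each
$x\in\Gamma_0$ and one constraint on $(x,x+s)$ for each $x$ and each step $s$, such that
the following holds. If $\varphi$ is satisfiable, so is the system. Otherwise, under
every assignment, an $\Omega(1/m_0)$ fraction of the points $x$ have a violated
constraint $(x,x+s)$.
\end{lemma}

\begin{proof}
Take $\lfloor|\Gamma_0|/n_1\rfloor$ disjoint copies of the formula, and place their
variables and clauses at distinct points of $\Gamma_0$. There are $\Omega(|\Gamma_0|)$
clauses. Split the incidences between variables and clauses into five matchings, and
extend each matching to a permutation of $\Gamma_0$. By (G1) and Fact~\ref{fact:benes},
each permutation is routed in $2m_0-1$ rounds of steps, with one packet at each point in
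each round.

The symbol at $x$ lists the value of the variable at $x$, if there is one, and a bit for
each packet that visits $x$. The constraints say that packets start with the value of
their variable, that they keep their bit at each step, and that each clause is satisfied
by the arriving bits. Checks at a single point use the step $s=0$. The violated
constraints at one point affect $O(m_0)$ clauses, and all unaffected clauses are
satisfied by the listed values.
\end{proof}

\subsection{Amplifying the Gap}

The gap $1/m_0$ is too small for parallel repetition, which would increase the dimension
by a factor $\poly(m_0)$. We first raise it to $1/\poly(q)$.

A \emph{view} at $y\in\Gamma_0$ assigns symbols to all points within $4q$ steps of $y$.
It has $2^{q^{O(1)}}$ bits. It is \emph{valid} if it satisfies all constraints among
these points. Given a view at every point, the \emph{agreement test} picks a uniform $y$
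and a random step $s$. It accepts if the views at $y$ and $y+s$ are valid and agree
wherever both are defined. If $\varphi$ is satisfiable, some views are always accepted.

\begin{lemma}[Agreement]\label{lem:agree}
If $\varphi$ is unsatisfiable, the test rejects any views with probability more than
$1/(100q^2)$.
\end{lemma}

\begin{proof}
Suppose not. Let $\sigma$ and $\sigma'$ be independent sums of $q$ independent random
steps. Let $\mathrm{pl}(x)$ be the most likely symbol given to $x$ by the view at
$x+\sigma$.

Fix a step $s=\beta e_z$, and let $z'$ be uniform. Consider two walks to
$x+s+\sigma+\sigma'$. The first starts at $x+\sigma$. It adds the summands of $\sigma'$,
and then the $q-1$ steps $-\beta e_{z+jz'}$, whose sum is $s$ by (G3). The second starts
at $x+s+\sigma'$ and adds the summands of $\sigma$. All visited points are within $4q$
steps of both $x$ and $x+s$.

Consider one move of the first walk. It goes from $x+\sigma+\rho$ along a step $s'$,
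where the pair $(\rho,s')$ is independent of $\sigma$. The law of $s'$ is at most $q$
times that of a random step. As a function of $x$, the probability that the test rejects
this move is therefore $P^qb$, for a function $b:\Gamma_0\to[0,1]$ of mean at most
$1/(100q)$. By (G2) and Chebyshev's inequality, $P^qb(x)\le1/(50q)$ for all but a
$(100q)^24^{-q}$ fraction of the points $x$. The same holds for the second walk, with
$\sigma'$ in place of $\sigma$.

There are fewer than $3q$ moves. So for all but an $O(q^34^{-q})$ fraction of the points
$x$, the following event has probability at least $0.94$: the views at $x+\sigma$ and
$x+s+\sigma'$ are valid and agree at both $x$ and $x+s$. Call $(x,s)$ \emph{typical} in
this case.

If $(x,0)$ is typical, two independent views agree at $x$ with probability at least
$0.94$. Then $\mathrm{pl}(x)$ has probability at least $0.94$. Now suppose that $(x,0)$,
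$(x+s,0)$ and $(x,s)$ are all typical. With probability at least $0.82$, the view at
$x+\sigma$ is valid and gives the symbols $\mathrm{pl}(x)$ and $\mathrm{pl}(x+s)$ to $x$
and $x+s$. So $\mathrm{pl}$ satisfies the constraint $(x,x+s)$. By a union bound over the
$q^{\tau+1}$ steps, only an $O(q^{\tau+4}4^{-q})=o(1/m_0)$ fraction of the points have a
violated constraint. This contradicts Lemma~\ref{lem:route}.
\end{proof}

\subsection{Drawing the Nets}

\begin{proof}[Proof of Proposition~\ref{prop:pcp}]
\emph{Repetition.}
Turn the agreement test into a projection game. The first player receives $(y,s)$ and
returns two views. The second receives one of the two endpoints at random and returns a
view. They win if the two views pass the test and the third matches the corresponding
one. If $\varphi$ is unsatisfiable, the value is at most $1-1/(200q^2)$. Repeat the game
$u=q^5$ times. By Fact~\ref{fact:rep}, the value drops below $1/2$.

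Call $(y_1,\dots,y_u)\in\Gamma_0^u$ the \emph{site} of the verifier's random string. Each
site has the same number $2^{q^{O(1)}}$ of random strings. Two strings that share a
question have sites at distance at most $2uq$ in the grid graph of $\Gamma_0^u$.

\emph{Composition.}
For each question introduce Boolean variables that encode the answer, using efficiently
encodable codes of constant relative distance and a common length $2^{q^{O(1)}}$. For
each random string, apply Fact~\ref{fact:tester} to a circuit that checks that its two
tables encode a winning pair of answers. Repeat clauses so that all strings have the same
number of them, up to a factor $2$. Place these clauses at the site of the string.

The union of these formulas is satisfiable if $\varphi$ is. Otherwise, decode each table
to a nearest codeword. For half of the strings the decoded answers lose, and then the two
tables are $\Omega(1)$-far from every accepted input. So the union has an $\Omega(1)$
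gap. Next apply the second part of Fact~\ref{fact:pcp}, placing each equality at the site
of one of the two occurrences that it ties. Now each variable occurs $O(1)$ times, in
clauses whose sites are pairwise within distance $2uq$. Each site holds between $1$ and
$2^{q^{O(1)}}$ clauses. We may assume that each clause has exactly three literals.

\emph{Constraints on products.}
Create two nodes $c,c'$ for each clause and two nodes $v,v'$ for each variable. Nodes
take values in $\{\pm1\}^3$, and the edges impose the following constraints:
\begin{itemize}
\item $c\odot c'$ lists values of the three variables of the clause that satisfy it;
\item $v\odot v'\in\{(1,1,1),(-1,-1,-1)\}$;
\item if $v$ is the $j$th variable of $c$, then $(c\odot v)_j=1$ and
$(c'\odot v')_j=1$.
\end{itemize}
This multigraph has degree $O(1)$. It is bipartite, with $c,v'$ on side $+$ and $c',v$ on
side $-$. A satisfying assignment of the formula satisfies all edges when the primed
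nodes are set to $(1,1,1)$. Conversely, read the value of a variable from
$(v\odot v')_1$. A clause is then satisfied whenever the $O(1)$ edges at its nodes and at
the nodes of its variables are. So the gap remains $\Omega(1)$. Place each edge at the
site of its clause, and place an edge $vv'$ at the site of any clause containing the
variable. Edges that share a node have sites within distance $2uq$.

\emph{Nets.}
Choose $m'=q^{O(1)}$ large enough for the following two choices. Give the edges at each
site distinct indices in $\Z_q^{m'}$. Fix a first edge at each node, and color the nodes
by $\Z_q^{m'}$ so that two nodes get distinct colors whenever their first edges have
sites within distance $4uq$. Greedy coloring works, because each node conflicts with
$2^{q^{O(1)}}$ others. Let
\[
\Gamma=\Gamma_0^u\times\Z_q^{m'}\times\Z_q^{m'}\times\Z_q .
\]
Let $B$ consist of $u$ diagonal copies of $B_0$, with zero rows for the new coordinates.
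An edge with site $y$ and index $j$ becomes the terminal $(y,j,0,0)$, and it keeps its
constraint.

Consider a node of color $\kappa$ whose edges have sites and indices
$(y_1,j_1),(y_2,j_2),\dots$, starting with its first edge. Its net is the union over $i$
of the paths
\[
(y_i,j_i,0,0)\to(y_i,j_i,\kappa,0)\to(y_i,j_i,\kappa,1)\to(y_1,j_1,\kappa,1).
\]
Each leg is a shortest path that changes only the indicated components. Nets of the same
side are disjoint in layer $0$ because they have different edges, and in layer $1$ by the
coloring. Each net is a union of $O(1)$ simple paths of length $q^{O(1)}$. The terminals
have density at least $q^{-2m'-1}$.

This is a grid instance of dimension $m=q^{\tau+5}+2m'+1$ and width $\Delta=q^{O(1)}$,
and it is built in time $2^{O(m\log q)}$. Since $q=\Theta_\tau((\log n)^{1/\tau})$, taking
$\tau$ to be a large multiple of $1/\xi$ gives the stated parameters. None of the gaps in
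this proof depends on $\tau$.
\end{proof}

\section{Proper Learning of Convex Sets}

The learner of Theorem~\ref{thm:upper} searches over a cover. To build a small cover
whose members are convex, we approximate distance functions by polynomials, and we
project each polynomial back onto convex functions. We use the following bound.

\begin{fact}[Ball \cite{Bal93}]\label{fact:ball}
Every convex subset of $\R^d$ has Gaussian surface area at most $4d^{1/4}$. Consequently,
$\gamma_d(0<\dist(\cdot,C)\le r)\le4d^{1/4}r$ for every convex $C$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $r=\eps d^{-1/4}$, $\delta=\eps r$, $m=\lceil\delta^{-2}\rceil$ and
$L=\sqrt{d/\eps}$. Take a $\delta$-net, in $L_2(\gamma_d)$, of the polynomials of degree
at most $m$ and norm at most $2L$. It has $\exp(d^{O(m)})$ elements. Partition the cube
$Q=[-L,L]^d$, which has measure at least $1-\eps$, into $(d/\eps)^{O(d)}$ cells $Q_i$
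with centers $x_i$ and diameter at most $\delta/\sqrt d$.

For each $P$ in the net, let $P_i$ be its Gaussian mean on $Q_i$. Solve the linear program
\[
\min\ \sum_i\gamma_d(Q_i)\,|a_i-P_i|\quad\text{subject to}\quad
g_i\in[-1,1]^d,\quad a_j\ge a_i+\langle g_i,x_j-x_i\rangle\ \text{ for all }i,j .
\]
The function $f_P(x)=\max_i(a_i+\langle g_i,x-x_i\rangle)$ is convex and
$\sqrt d$-Lipschitz, and $f_P(x_i)=a_i$. Let $\mathcal H$ consist of the empty set and
the polyhedra $\{f_P\le r\}$.

We claim that every convex $C$ is within Gaussian distance $17\eps$ of a member of
$\mathcal H$. We may assume that $\gamma_d(C)>\eps$, so that $C$ meets the ball of radius
$L$. The function $f=\dist(\cdot,C)$ is convex and $1$-Lipschitz, and $\|f\|_2\le2L$. If
$f_j$ is its Hermite component of degree $j$, then
$\sum_jj\|f_j\|_2^2=\E|\nabla f|^2\le1$. So $f$ is within $2\delta$ of some $P$ in the
net. The values and subgradients of $f$ at the centers are feasible for the program, with
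objective at most $3\delta$. Hence $\sum_i\gamma_d(Q_i)|f_P(x_i)-f(x_i)|\le6\delta$, and
$\int_Q|f_P-f|\,d\gamma_d\le8\delta$. Up to a null set, the symmetric difference of $C$
and $\{f_P\le r\}$ is contained in
\[
Q^c\ \cup\ \{x\in Q:|f_P-f|>r\}\ \cup\ \{0<f\le2r\}.
\]
By Markov's inequality and Fact~\ref{fact:ball}, these sets have measures at most $\eps$,
$8\eps$ and $8\eps$. This proves the claim.

The learner returns the member of $\mathcal H$ with the least empirical error on
$O(\log|\mathcal H|/\eps^2)=d^{O(m)}$ samples. By Hoeffding's inequality and a union
bound, its error is at most $\OPT+18\eps$ with probability $0.9$. Since
$m=O(\sqrt d/\eps^4)$, rescaling $\eps$ completes the proof.
\end{proof}

\begin{thebibliography}{BGHMRS15}\small
\setlength{\itemsep}{0pt}
\bibitem[ALP22]{ALP22} M.~A. Abam, A.~M. Lavasani, and D.~Pankratov. Maximum weight convex polytope. arXiv:2207.12915, 2022.
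\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 1998.
\bibitem[BMV24]{BMV24} M.~Bafna, D.~Minzer, and N.~Vyas. Quasi-linear size PCPs with small soundness from HDX. arXiv:2407.12762, 2024.
\bibitem[Bal93]{Bal93} K.~Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.}, 1993.
\bibitem[BGHMRS15]{BGHMRS15} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer. Making the long code shorter. \emph{SIAM J. Comput.}, 2015.
\bibitem[Ben64]{Ben64} V.~E. Bene\v{s}. Permutation groups, complexes, and rearrangeable connecting networks. \emph{Bell System Tech. J.}, 1964.
\bibitem[BGHSV06]{BGHSV06} E.~Ben-Sasson, O.~Goldreich, P.~Harsha, M.~Sudan, and S.~Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. \emph{SIAM J. Comput.}, 2006.
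\bibitem[DKKTZ21]{DKKTZ21} I.~Diakonikolas, D.~M. Kane, V.~Kontonis, C.~Tzamos, and N.~Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. \emph{COLT}, 2021.
\bibitem[DKM19]{DKM19} I.~Diakonikolas, D.~M. Kane, and P.~Manurangsi. Nearly tight bounds for robust proper learning of halfspaces with a margin. \emph{NeurIPS}, 2019.
\bibitem[DKPZ21]{DKPZ21} I.~Diakonikolas, D.~M. Kane, T.~Pittas, and N.~Zarifis. The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. \emph{COLT}, 2021.
\bibitem[DKR23]{DKR23} I.~Diakonikolas, D.~M. Kane, and L.~Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. \emph{ICML}, 2023.
\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.
\bibitem[DM11]{DM11} I.~Dinur and O.~Meir. Derandomized parallel repetition via structured PCPs. \emph{Comput. Complexity}, 2011.
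\bibitem[DS14]{DS14} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. \emph{STOC}, 2014.
\bibitem[Fei98]{Fei98} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 1998.
\bibitem[HSSV22]{HSSV22} D.~Hsu, C.~Sanford, R.~A. Servedio, and E.~V. Vlatakis-Gkaragkounis. Near-optimal statistical query lower bounds for agnostically learning intersections of halfspaces with Gaussian marginals. \emph{COLT}, 2022.
\bibitem[KKMS08]{KKMS08} A.~T. Kalai, A.~R. Klivans, Y.~Mansour, and R.~A. Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.}, 2008.
\bibitem[KN06]{KN06} S.~Khot and A.~Naor. Nonembeddability theorems via Fourier analysis. \emph{Math. Ann.}, 2006.
\bibitem[KOS08]{KOS08} A.~R. Klivans, R.~O'Donnell, and R.~A. Servedio. Learning geometric concepts via Gaussian surface area. \emph{FOCS}, 2008.
\bibitem[LMV26a]{LMV26a} J.~Lange, C.~Marcussen, and A.~Vasilyan. Geometrically constrained learning I: Agnostically learning adversarially robust classifiers. arXiv:2611.27852, 2026.
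\bibitem[LMV26b]{LMV26b} J.~Lange, C.~Marcussen, and A.~Vasilyan. Geometrically constrained learning II: Agnostic proper learning of Lipschitz functions. arXiv:2611.27700, 2026.
\bibitem[LV25]{LV25} J.~Lange and A.~Vasilyan. Agnostic proper learning of monotone functions: beyond the black-box correction barrier. \emph{SIAM J. Comput.}, 2025.
\bibitem[Naz03]{Naz03} F.~Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. \emph{Geometric Aspects of Functional Analysis}, 2003.
\bibitem[PY91]{PY91} C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{J. Comput. System Sci.}, 1991.
\bibitem[PSW26]{PSW26} L.~Pesenti, L.~Slot, and M.~Wiedmer. Agnostic learning in (almost) optimal time via Gaussian surface area. arXiv:2603.06027, 2026.
\bibitem[PMMN25]{PMMN25} R.~Ferreira Pinto Jr., C.~Marcussen, E.~Mossel, and S.~Nadimpalli. Learning and testing convex functions. arXiv:2511.11498, 2025.
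\bibitem[Pr\'e73]{Pre73} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)}, 1973.
\bibitem[TV26]{TV26} S.~Tikhonov and A.~Vasilyan. Proper agnostic learning of functions of halfspaces under Gaussian marginals. arXiv:2605.27594, 2026.
\end{thebibliography}

\appendix

\section{Dimension-Free Smoothness}\label{app:smooth}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
Let $\mathbb L=\frac1{20}\Z$. Fix a smooth function $b$ supported on
$[-\frac1{20},\frac1{20}]$ with $\sum_{j\in\mathbb L}b(u-j)^2=1$ for all $u$. Define
\[
\chi_S(v):=\sum_{c\in\mathbb L^m\cap S^{0.25}}\ \prod_{i=1}^mb(v_i-c_i)^2 .
\]
The sum over all of $\mathbb L^m$ equals $1$, and only points $c$ with
$\|c-v\|_\infty\le0.05$ contribute to it. This gives the stated values and the
compatibility with translations.

For the derivatives, let $\mathbf b(u)=(b(u-j))_{j\in\mathbb L}$, which is a unit vector,
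and let $\mathbf B(v)=\mathbf b(v_1)\otimes\dots\otimes\mathbf b(v_m)$. Then
$\chi_S=\langle\mathbf B,\Pi\mathbf B\rangle$ for a coordinate projection $\Pi$. Since
$\mathbf b'\perp\mathbf b$, the tensors $\partial_i\mathbf B$ are pairwise orthogonal. So
are the tensors $\partial_i\partial_j\mathbf B$ with $i<j$. All first and second partial
derivatives of $\mathbf B$ have norm $O(1)$. For a unit vector $x$, we thus have
$|\partial_x\mathbf B|=O(1)$ and
\[
|\partial_x^2\mathbf B|\le O\Big(\sum_ix_i^2\Big)
+O\Big(\Big(\sum_{i<j}x_i^2x_j^2\Big)^{1/2}\Big)=O(1).
\]
The product rule gives $\|\chi_S\|_{C^2}=O(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Let $\tilde f(\alpha)=f(v(\alpha))$, and let $U$ be uniform on $[0,1]^{m_1}$. Define
\[
\cE f(z):=\E_U\,\tilde f\Big(\big(\alpha_j+(1-\psi(2r_j))\,U_j\big)_{j\le m_1}\Big).
\]
If $r_j\le1/2$, the $j$th argument is uniform on $\R/\Z$ whatever $z_j$ is. So $\cE f$ is
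well defined, and it does not depend on $z_j$ in that range. Part (a) is immediate. Part
(c) follows from Jensen's inequality and the translation invariance of $d\alpha$.

For (b), the map $\alpha\mapsto v(\alpha)$ is $2\Delta$-Lipschitz. So
$|\nabla\tilde f|\le2\Delta\sup|\nabla f|$ and
$\|\nabla^2\tilde f\|\le M:=4\Delta^2\sup\|\nabla^2f\|$. By periodicity,
$\partial_j\tilde f$ vanishes somewhere on every circle in direction $j$, and therefore
$|\partial_j\tilde f|\le M$. Near any given point, replace the $j$th argument by $U_j$
for each $j$ with $r_j<1/2$. Each remaining argument is a function of $z_j$ alone, with
first and second derivatives of size $O(1)$. By the chain rule, the gradient has norm
$O(\sup|\nabla\tilde f|)$. The Hessian is the sum of a term of norm $O(M)$ and a
block-diagonal matrix whose blocks have norm $O(|\partial_j\tilde f|)=O(M)$.
\end{proof}

\end{document}
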